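# Zariski's conjecture for radicals of bounded depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1926 Zariski suggested that a generic curve of large genus cannot be parametrized by radicals, even by a many-to-one parametrization. We prove this for radicals of bounded nesting depth, with no restriction on their number or their orders. Precisely, for every $\ell$, a generic curve of sufficiently large genus is not dominated by any Galois cover of $\mathbb P^1$ whose group is solvable of derived length at most $\ell$. The bound on the genus is explicit, and for $\ell=1$ it is the sharp bound $g\ge3$. We prove the analogous theorem for generic abelian varieties, and deduce that the maximal $\ell$-step solvable extension of a complex function field is never ample.

## 1. Introduction

Varieties are complex and irreducible, and curves are smooth and projective, unless we say otherwise. A curve, or a polarized abelian variety of any polarization type, is *generic* if its moduli point lies on no proper subvariety defined over $\overline{\mathbb Q}$. A very general one is generic.

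### The problem and previous results

A curve $C$ is *rationally uniformized by radicals* if it has a map to $\mathbb P^1$ with solvable monodromy group. It is *algebraically uniformized by radicals* if it is dominated by such a curve. Equivalently, $C$ has a nonconstant point whose coordinates are expressible by radicals in a parameter $t$.

Answering a question of Enriques, Zariski [Z] proved that a generic curve of genus $g>6$ is not rationally uniformized by radicals. He raised the question for algebraic uniformization and thought a positive answer unlikely. We call his suggestion a conjecture.

**Zariski's conjecture.** A generic curve of sufficiently large genus is not algebraically uniformized by radicals.

The following was known.

* Zariski's theorem holds on a dense Zariski open subset of the moduli space (Neubauer [N], Guralnick–Neubauer [GN]). This concerns maps from $C$ itself to $\mathbb P^1$.
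* The two notions of uniformization differ. Pirola–Schlesinger [PS] gave an example of genus 7, and Pirola–Rizzi–Schlesinger [PRS] one of genus 9. The authors of [PS] report knowing of no progress on the conjecture since Zariski's paper.
* For $g\ge5$ and $G\subset S_m$ solvable and transitive, $C^m/G$ is of general type (Rawson [R]). The conjecture asks for more: these varieties should contain no rational curves.
* A very general abelian variety of dimension at least 3 receives no nonconstant map from a hyperelliptic curve (Pirola [P]). Alzati–Pirola [AP] and Voisin [V] treated higher gonality. Martin [Ma] excluded gonality at most $D$ in dimension at least $2D-2$, for $D\ge3$.

Gonality bounds exclude covers of $\mathbb P^1$ of bounded degree. To my knowledge, it was not known for any genus that a generic curve is dominated by no curve $y^m=f(t)$, with $m$ arbitrary.

### Results

For a field $F\supset\mathbb C$, put $F^{(0)}=F$, and obtain $F^{(i+1)}$ by adjoining all roots of all elements of $F^{(i)}$. Thus $F^{(i+1)}$ is the maximal abelian extension of $F^{(i)}$. The *radical depth* of $C$ is the least $\ell$ such that $C$ has a nonconstant point over $\mathbb C(t)^{(\ell)}$. It is infinite if there is no such $\ell$.

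An *$(\ell,D)$-tower* is a curve $X$ with finite maps
$$X=X_\ell\to X_{\ell-1}\to\dots\to X_0=\mathbb P^1,$$
each of which either is Galois with abelian group, of arbitrary order, or has degree at most $D$. A curve has radical depth at most $\ell$ exactly when an $(\ell,1)$-tower dominates it.

**Theorem A.** *For all $\ell,D\ge1$ there is an integer $g(\ell,D)$ with the following property. If $C$ is a generic curve of genus at least $g(\ell,D)$, then every morphism from an $(\ell,D)$-tower to $C$, or even to its Jacobian, is constant. One can take*
$$g(1,1)=3,\qquad g(\ell,1)\le 2^{2^{2^{\ell+2}}}.$$
*In particular, a generic curve of genus $g\geq 3$ has radical depth greater than $\log_2\log_2\log_2g-2$.*

**Theorem B.** *For all $\ell,D\ge1$ there is an integer $n(\ell,D)$ such that every morphism from an $(\ell,D)$-tower to a generic abelian variety of dimension at least $n(\ell,D)$ is constant. One can take*
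$$n(1,1)=3,\qquad n(2,1)=22,\qquad n(\ell,1)\le 2^{2^\ell+\ell}.$$

The two bounds equal to 3 are sharp, since curves of genus 2 are hyperelliptic. Theorem B contains Pirola's theorem. It also contains, without her numerical bound, Voisin's theorem that the minimal gonality of curves on a very general abelian variety tends to infinity with the dimension.

A field is *ample* (or *large*) if every curve over it with a smooth rational point has infinitely many rational points; see [BF].

**Corollary C.**

1. *Let $C$ be generic of genus at least $g(\ell+1,D)$. For every $m$ and every solvable $G\subset S_m$ of derived length at most $\ell$, every morphism from a curve of gonality at most $D$ to $C^m/G$ is constant.*
2. *Let $F\ne\mathbb C$ be a finitely generated extension of $\mathbb C$, and let $\ell\geq 1$. Then $C(F^{(\ell)})=C(\mathbb C)$ for every generic curve $C$ of sufficiently large genus, and $F^{(\ell)}$ is not ample.*

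Our bound on the genus depends on $\ell$. The full conjecture asks for one genus that works for all $\ell$, and we do not prove that.

### Method

Suppose a solvable group $G$ acts on a variety $Z$ that has no invariant holomorphic top form. Suppose also that some nonzero top form on $Z$ is built from maps to a generic abelian variety $A$.

We climb the derived series of $G$. At each step we take an eigencomponent of the form and multiply it by the expression with complex conjugate coefficients. The characters cancel, whatever their order. To make room for the product we double the dimension of $Z$, by deforming $A$ while keeping a quotient of $A$ fixed. After $\ell$ steps we reach an invariant top form, a contradiction.

The difficulty is to show that the product is nonzero. This is Proposition 4.1, the main new ingredient. Its bounds are independent of the group and of the degrees of the maps.

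The use of holomorphic forms goes back to Mumford [Mu]. Deforming $A$ with a fixed quotient is Pirola's idea [P], developed in [AP, V, Ma]. When $Z$ is a curve, our products are versions of the adjoint forms of Collino–Pirola [CP].

## 2. The inductive statement

Let $Z$ be a smooth projective variety and $A$ an abelian variety. A *symbol of degree $k$* on $(Z,A)$ is a finite formal sum
$$c=\sum_q c_q\,[q_1,\dots,q_k],\qquad c_q\in\mathbb C,$$
where the $q_a:Z\to A$ are morphisms. We define $\bar c$ by conjugating the coefficients, and $c\otimes c'$ by concatenating tuples. A group acting on $Z$ acts on symbols by precomposition.

For a tuple $w=(w_1,\dots,w_k)$ of 1-forms on $A$, put
$$\theta_c(w)=\sum_qc_q\;q_1^*w_1\wedge\dots\wedge q_k^*w_k .$$
Call $c$ *visible* if $\theta_c(w)\ne0$ for some tuple $w$ of holomorphic 1-forms. Note that
$$\theta_{\bar c}(\bar w)=\overline{\theta_c(w)}.\tag{1}$$

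A chain of finite groups $H_0\subset\dots\subset H_\ell=G$ is *$D$-admissible* if each $H_{i-1}$ either is normal in $H_i$ with abelian quotient or has index at most $D$ in $H_i$.

**Theorem 2.1.** *For $k,D\ge1$ and $\ell\ge0$ there is an integer $\mu_D(k,\ell)$ with the following property. Let $H_0\subset\dots\subset H_\ell=G$ be $D$-admissible. Let $G$ act on a smooth projective $k$-fold $Z$ with $H^0(Z,K_Z)^G=0$. Let $A$ be generic of dimension at least $\mu_D(k,\ell)$. Then no $H_0$-invariant symbol of degree $k$ on $(Z,A)$ is visible.*

*For $\ell\ge1$ and $m=2^{\ell-1}$, one can take*
$$\mu_1(1,\ell)=m\binom{2m}{m}+m^2+4m-2\le 2^{2^\ell+\ell}.$$

This implies Theorem B, apart from the value $n(1,1)=3$, which is proved in §7. Indeed, given a tower $X$, let $Z$ be the Galois closure of $X\to\mathbb P^1$ and put $H_i=\operatorname{Gal}(Z/X_{\ell-i})$. Then $H^0(Z,K_Z)^G=0$. A nonconstant map $X\to A$ gives a visible $H_0$-invariant symbol of degree 1.

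## 3. Deforming the data

We fix the following data in §§3–5:

* a generic abelian variety $A$ of dimension $n$ and polarization type $\delta$;
* a smooth projective $k$-fold $Z$ with an action of a finite group $G$, such that $H^0(Z,K_Z)^G=0$;
* a finite $G$-stable set of morphisms $q:Z\to A$, from which all symbols on $(Z,A)$ will be built.

These data are defined over a finitely generated $\overline{\mathbb Q}$-subalgebra of $\mathbb C$. Since $A$ is generic, its spectrum dominates the moduli stack $\mathscr A_{n,\delta}$, and after localization it is smooth over that stack. Extend scalars to $\mathbb C$ and take a transversal slice through the point given by the inclusion into $\mathbb C$.

We obtain a smooth affine variety $S$, étale over $\mathscr A_{n,\delta}$, with its abelian scheme $\mathcal A\to S$. We also obtain a smooth projective family $\mathcal Z\to S$ with connected fibres and a fibrewise $G$-action, and $S$-morphisms $q:\mathcal Z\to\mathcal A$ permuted by $G$. One fibre is the original data. The dimension of the space of invariant holomorphic top forms is constant in such a family, so it is zero on every fibre.

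Identify a small neighbourhood $U\subset S$ of the base point with an open subset of the Siegel upper half space. Then
$$\mathcal A_\tau=N/(\delta\mathbb Z^n+\tau\mathbb Z^n),\qquad N=\mathbb C^n.$$
We view $N$ as column vectors, and $W=N^*$ as row vectors or as holomorphic 1-forms on $\mathcal A_\tau$. The tangent space of $U$ is the space $\operatorname{Sym}^2N$ of symmetric matrices. For a subspace $E\subset N$, we write $E^\perp\subset W$ for its annihilator. The subspace $\operatorname{Sym}^2E$ consists of the symmetric matrices with image in $E$.

Locally on $\mathcal Z_U$, lift $q$ to a holomorphic map $z$ with values in $N$. Write $z=\delta\alpha+\tau\beta$, with $\alpha$ and $\beta$ real. Set
$$\eta_q=\delta\,d\alpha+\tau\,d\beta=dz-(d\tau)\beta .$$
Changing the lift changes $\alpha$ and $\beta$ by constants. So $\eta_q$ is a globally defined $C^\infty$ form of type $(1,0)$ on $\mathcal Z_U$, with values in $N$.

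For a symbol $c$ of any degree $r$ and for $w\in W^r$, define
$$\tilde\theta_c(w)=\sum_q c_q\;w_1\eta_{q_1}\wedge\dots\wedge w_r\eta_{q_r}.$$
This form on $\mathcal Z_U$ restricts to $\theta_c(w)$ on $Z$, and
$$\tilde\theta_{c\otimes c'}(w,w')=\tilde\theta_c(w)\wedge\tilde\theta_{c'}(w').$$

Let $\mathcal T$ be the restriction to $Z$ of the holomorphic tangent bundle of $\mathcal Z$. There is an exact sequence
$$0\to T_Z\to\mathcal T\xrightarrow{\;p\;}\operatorname{Sym}^2N\otimes\mathcal O_Z\to0 .$$
For $u\in N$, put $\gamma_u=u^t(\tau-\bar\tau)^{-1}d\bar z$. The map $u\mapsto\gamma_u$ is a linear isomorphism from $N$ onto the antiholomorphic 1-forms on $A$.

Since $z-\bar z=(\tau-\bar\tau)\beta$, on $Z$ we have $\bar\partial\beta=-(\tau-\bar\tau)^{-1}q^*d\bar z$. Hence, for a local holomorphic section $\xi$ of $\mathcal T$,
$$\bar\partial\big(\eta_q(\xi)\big)=p(\xi)\,(\tau-\bar\tau)^{-1}q^*d\bar z .\tag{2}$$
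If $p(\xi)=yu^t+uy^t$, the right side is $y\,q^*\gamma_u+u\,q^*\gamma_y$.

## 4. The nonvanishing theorem

**Proposition 4.1.** *For $k,s,M\ge1$ there is an integer $\nu(k,s,M)$ such that the following holds when $n\ge\nu(k,s,M)$.*

*Let $\mathcal C$ be a set of at most $M$ symbols of degree $k$. Let $d_0,\dots,d_s$ be symbols of degree $k$ such that $d_0,\bar d_1,\dots,\bar d_s$ are visible. Then there exist a point $x\in Z$, a subspace $E\subset N$ of dimension $2ks$, and tuples*
$$\xi^0,\dots,\xi^s\in(\mathcal T_x)^k,\qquad w^0,\dots,w^s\in(E^\perp)^k$$
*with the following properties.*

* **(a)** *The tuple $\xi^0$ is a basis of $T_xZ$. The $k(s+1)$ vectors in $\xi^0,\dots,\xi^s$ are linearly independent, and $p$ maps them into $\operatorname{Sym}^2E$.*
* **(b)** *We have $\tilde\theta_{d_j}(w^j)(\xi^j)\ne0$ for $0\le j\le s$.*
* **(c)** *For $c\in\mathcal C$ and $i<j$, the form $\tilde\theta_c(w^i)$ vanishes on every $k$-tuple of these vectors that contains a member of $\xi^j$.*

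*One can take $\nu(k,1,1)=k\binom{2k}k+k^2+2k$.*

The idea is to construct a complete family of choices satisfying (a) and (c). A cup product on that family then shows that (b) cannot fail identically.

**Proof.** Define recursively, for $1\le j\le s$,
$$r_j=M\left[\binom{k(j+1)}k-\binom{kj}k\right]\Big[1+\sum_{0<i<j}(h_i-1)^k\Big],\qquad h_j=r_j+k+1.$$
Put $\nu=k+k\sum_{j=1}^s(h_j+1)$. For $s=M=1$ this is the stated value.

*Step 1: a decomposition of $N$.* Partition a general basis of $N$ to get
$$N=\bigoplus_{a=1}^kN_{0a}\ \oplus\ \bigoplus_{j=1}^s\bigoplus_{a=1}^k\big(\mathbb Cu_{ja}\oplus N_{ja}\big)\ \oplus\ N',$$
where $\dim N_{0a}=1$ and $\dim N_{ja}=h_j$ for $j\ge1$. Let $\operatorname{pr}_{ia}$ be the projection onto $N_{ia}$. Let $w^0$ be the tuple of dual basis vectors corresponding to the lines $N_{0a}$.

We may assume that on $Z$
$$\theta_{d_0}(w^0)\ne0,\qquad \theta_{d_j}(\gamma_{u_{j1}},\dots,\gamma_{u_{jk}})\ne0\quad(1\le j\le s).\tag{3}$$
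Indeed, by visibility and (1), each of these is a nonempty Zariski open condition on the basis.

For $j\ge1$, let $\mathcal T_{ja}\subset\mathcal T$ be the subbundle of vectors $\xi$ such that $p(\xi)=yu_{ja}^t+u_{ja}y^t$ for some $y=y(\xi)\in N_{ja}$. We have an exact sequence
$$0\to T_Z\to\mathcal T_{ja}\xrightarrow{\;y\;}N_{ja}\otimes\mathcal O_Z\to0.$$
Every projection $\operatorname{pr}_{ia}$ kills all the vectors $u_{jb}$. So for a holomorphic section $\xi$ of $\mathcal T_{jb}$, formula (2) gives
$$\bar\partial\big(\operatorname{pr}_{ia}\eta_q(\xi)\big)=\begin{cases}y(\xi)\,q^*\gamma_{u_{jb}}&\text{if }(i,a)=(j,b),\\0&\text{otherwise.}\end{cases}\tag{4}$$
This identity persists under holomorphic pullback. We omit pullbacks from the notation.

*Step 2: a complete family of choices.* We shall construct surjective morphisms of smooth projective $k$-folds
$$Y_s\to\dots\to Y_1\to Y_0=Z,$$
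and line subbundles $L_{ja}\subset\mathcal T_{ja}$ on $Y_j$ on which $y$ vanishes nowhere. Given these, put
$$\mathcal F_j=T_Z\oplus\bigoplus_{1\le i\le j}\bigoplus_aL_{ia},\qquad Q_{0a}=N_{0a}\otimes\mathcal O,\qquad Q_{ja}=(N_{ja}\otimes\mathcal O)/y(L_{ja}).$$
Let $\eta_q^{ia}:\mathcal T\to Q_{ia}$ be induced by $\operatorname{pr}_{ia}\eta_q$. For a symbol $c$ of degree $k$, set
$$\Theta_c^i=\sum_qc_q\;\eta^{i1}_{q_1}\wedge\dots\wedge\eta^{ik}_{q_k}.$$
This is an alternating $k$-form on $\mathcal T$ over $Y_i$, with values in $Q_{i1}\otimes\dots\otimes Q_{ik}$. By (4), each $\eta_q^{ia}$ is holomorphic on $\mathcal F_i$, and on every $\mathcal T_{jb}$ with $j>i$.

We require the following condition.

> $(*_j)$ For $c\in\mathcal C$ and $i<j$, the form $\Theta^i_c$ vanishes on each summand of $\bigwedge^k(\mathcal F_{j-1}\oplus L_{j1}\oplus\dots\oplus L_{jk})$ that involves some $L_{ja}$.

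Suppose $Y_{j-1}$ has been constructed. Let $P$ be the fibre product over $Y_{j-1}$ of the bundles of lines $\mathbb P(\mathcal T_{j1}),\dots,\mathbb P(\mathcal T_{jk})$. Let $L_{ja}$ be the tautological line bundles, and read the direct sum in $(*_j)$ as an external one. Then $(*_j)$ is the vanishing of a holomorphic section of a vector bundle of rank at most $r_j$ on the smooth projective variety $P$.

The zero locus of this section meets every fibre of $P\to Y_{j-1}$. To see this, choose the lines $L_{j1},\dots,L_{jk}$ in order. The equations whose last line is $L_{ja}$ impose at most $r_j$ homogeneous linear conditions on a space of dimension $k+h_j>r_j$, so they have a nonzero solution.

Hence some irreducible component $R$ of the zero locus surjects onto $Y_{j-1}$, and $\dim R\ge\dim P-r_j$.

Let $\Delta\subset P$ be the locus where some $L_{ja}$ lies in $T_Z$, that is, where $y(L_{ja})=0$. It has codimension $h_j$, so
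$$\dim\Delta=\dim P-r_j-k-1<\dim R-k .$$
Cut $R$ by $\dim R-k$ general hyperplanes in a projective embedding of $P$. The intersection has dimension $k$ and misses $\Delta$. It still surjects onto $Y_{j-1}$, since every fibre of $R\to Y_{j-1}$ has dimension at least $\dim R-k$. Let $Y_j$ be a resolution of a component that surjects onto $Y_{j-1}$. This completes the construction.

*Step 3: a cup product.* Fix $j\ge1$. We claim that $\Theta^j_{d_j}$ is not identically zero on $L_{j1}\otimes\dots\otimes L_{jk}$. Drop the index $j$ from $Y,L,N,Q,u$, and write $d_j=\sum_q\lambda_q[q_1,\dots,q_k]$.

Let $e_a\in H^1(Y,Q_a^*\otimes L_a)$ be the class of the extension
$$0\to L_a\xrightarrow{\;y\;}N_a\otimes\mathcal O_Y\to Q_a\to0 .$$
Restricting $\eta_q^{ja}$ to $L_b$ gives a holomorphic section
$$\sigma(q;a,b)\in H^0(Y,Q_a\otimes L_b^{-1}).$$
Its contraction with $e_a$ lies in $H^1(Y,L_a\otimes L_b^{-1})$. This class is represented by $\bar\partial$ of any $C^\infty$ lift of the section to $N_a\otimes L_b^{-1}$. One such lift is $\operatorname{pr}_{ja}\eta_q|_{L_b}$. Thus (4) gives
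$$e_a\cdot\sigma(q;a,b)=\begin{cases}[q^*\gamma_{u_a}]\in H^1(Y,\mathcal O_Y)&\text{if }a=b,\\0&\text{if }a\ne b.\end{cases}\tag{5}$$

The restriction of $\Theta^j_{d_j}$ to $L_1\otimes\dots\otimes L_k$ is the section
$$\sum_q\lambda_q\sum_{\pi\in S_k}\operatorname{sgn}(\pi)\bigotimes_{a=1}^k\sigma(q_a;a,\pi(a))$$
of $\bigotimes_a(Q_a\otimes L_a^{-1})$. Contract it with $e_1\cup\dots\cup e_k$. By (5), only the identity permutation contributes. The result is
$$\pm\big[\theta_{d_j}(\gamma_{u_1},\dots,\gamma_{u_k})\big]\in H^k(Y,\mathcal O_Y).$$
The form in brackets is antiholomorphic. It is nonzero by (3), because $Y\to Z$ is surjective. By Hodge theory, a nonzero antiholomorphic form on a smooth projective variety has nonzero Dolbeault class. This proves the claim.

*Step 4: conclusion.* Choose a point of $Y_s$ where $\theta_{d_0}(w^0)$, regarded as a section of the pullback of $K_Z$, and the $s$ sections of Step 3 are all nonzero. Let $x$ be its image in $Z$, and let $\xi^0$ be a basis of $T_xZ$. For $j\ge1$, let $\xi^j_a$ span the fibre of $L_{ja}$.

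Pure tensors span a tensor product. So for $j\ge1$ we can choose $w^j_a$ in the fibre of $Q_{ja}^*$ such that $w^j_1\otimes\dots\otimes w^j_k$ does not annihilate $\Theta^j_{d_j}(\xi^j)$. Regard $w_a^j$ as an element of $W$ through $\operatorname{pr}_{ja}$. This gives (b).

Let $E$ be spanned by the $2ks$ independent vectors $u_{ja}$ and $y(\xi^j_a)$. All the $w^i_a$ annihilate $E$, and (a) holds. Finally, (c) follows from $(*_j)$, applied with the largest index $j$ that occurs in the given tuple. ∎

## 5. From tangent vectors to a variety

**Lemma 5.1.** *Let $c$ be a symbol of degree $k'\ge k$, and let $E\subset N$ have dimension $e$, with $0<e<n$. Suppose there are $x\in Z$, $w\in(E^\perp)^{k'}$ and a $k'$-dimensional subspace $\Pi\subset\mathcal T_x$ such that*
$$T_xZ\subset\Pi,\qquad p(\Pi)\subset\operatorname{Sym}^2E,\qquad\tilde\theta_c(w)|_\Pi\ne0 .$$
*Then there exist:*

* *a generic abelian variety $B$ of dimension $n-e$;*
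* *a smooth projective $k'$-fold $Z'$ with a $G$-action such that $H^0(Z',K_{Z'})^G=0$;*
* *a visible symbol of degree $k'$ on $(Z',B)$, fixed by every element of $G$ that fixes $c$.*

**Proof.** Let $x$ vary in $\mathcal Z_U$. The quadruples $(x,E,\Pi,w)$ satisfying the stated inclusions form a fibre bundle over $\mathcal Z_U\times\operatorname{Gr}(e,N)$. Nonvanishing is an open condition on this bundle. So the pairs $(\tau,E)$ for which suitable $x,\Pi,w$ exist form a nonempty open set $\Omega\subset U\times\operatorname{Gr}(e,N)$, in the classical topology.

*Making $E$ rational.* Regard $\tau$ as a complex structure $J$ on the symplectic space $V=H_1(A,\mathbb R)$. Then $E$ is a $J$-stable, hence symplectic, real subspace. The group $\operatorname{Sp}(V)$ acts transitively on the symplectic subspaces of dimension $2e$, and the rational ones are dense among them. Choose $\varphi\in\operatorname{Sp}(V)$ near the identity with $\varphi E$ rational. Replacing $(J,E)$ by $(\varphi J\varphi^{-1},\varphi E)$, we stay in $\Omega$.

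Now $E$ is the Lie algebra of an abelian subvariety $A'\subset\mathcal A_\tau$. Write $J=J'\oplus J''$ on $E$ and its symplectic complement. Polarize $B=\mathcal A_\tau/A'$ by a multiple of the symplectic form on that complement. As $J''$ varies, $B$ runs through the polarized abelian varieties of a fixed type. The nongeneric ones form a countable union of proper analytic subsets. After a small change of $J''$, we may therefore assume that $B$ is generic. Fix $x,\Pi,w$ for this new pair $(\tau,E)\in\Omega$.

*Deforming with $B$ fixed.* Let $A''$ be the abelian subvariety complementary to $A'$. Then $\mathcal A_\tau=(A'\times A'')/\Phi$ for a finite group $\Phi$. Let $A'$ vary in its fine moduli space with a sufficiently divisible level structure, keeping $A''$ and $\Phi$ fixed. The quotients form an algebraic family of abelian varieties of type $\delta$, each with a surjection onto $B$. Its period map is locally the immersion $J'\mapsto J'\oplus J''$.

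Take the fibre product of this moduli space with $S$ over $\mathscr A_{n,\delta}$, and take the component through our point. We get a smooth variety $S'$ of dimension $e(e+1)/2$, immersed in $S$, and a homomorphism $\rho:\mathcal A_{S'}\to B\times S'$.

Let $\omega$ be a holomorphic 1-form on $B$. Near our point, write its pullback to the fibres of $\mathcal A_{S'}$ as $v\,dz$, with $v\in W$. Its periods $v\delta$ and $v\tau$ are locally constant. Hence $v$ is constant and $v\,d\tau=0$ on $S'$. As $\omega$ varies, $v$ runs through $E^\perp$.

It follows that the tangent space of $S'$ is contained in $\operatorname{Sym}^2E$, and the two are equal by dimension. It also follows that, over a neighbourhood of our point in $S'$,
$$(\rho\circ q)^*\omega=v\,dz=v\,\eta_q.\tag{6}$$

*The variety $Z'$.* Choose a smooth affine locally closed subvariety $T\subset S'$ through our point, with tangent space $p(\Pi)$. Then $\mathcal Z_T$ is smooth of dimension $k'$, and its tangent space at $x$ is $\Pi$. Let $Z'$ be a smooth projective $G$-equivariant compactification of $\mathcal Z_T$.

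An invariant holomorphic top form on $Z'$, divided by a local volume form on $T$, gives an invariant holomorphic top form on each fibre. So it is zero.

The maps $\rho\circ q$ extend to morphisms $Z'\to B$, because a rational map from a smooth variety to an abelian variety is a morphism. Replace each $q$ in $c$ by $\rho\circ q$. This operation is $G$-equivariant, and the resulting symbol is visible by (6). ∎

## 6. Proof of Theorem 2.1

We use induction on $\ell$, for all $k$ and all polarization types simultaneously. If $\ell=0$, then for an invariant symbol $c$ each $\theta_c(w)$ with $w$ holomorphic is an invariant top form, hence zero. So we take $\mu_D(k,0)=1$.

Let $\ell\ge1$, and suppose $c$ is visible and $H_0$-invariant. Apply §3 to the morphisms occurring in $c$ and their $G$-translates. We shall produce a visible $H_1$-invariant symbol of top degree on a new pair $(Z',B)$.

**Case 1: $H_0$ is normal in $H_1$, with abelian quotient.** Decompose $c$ into eigenvectors for $H_1/H_0$. One component is visible, so we may assume that $H_1$ acts on $c$ by a character $\chi$. It then acts on $\bar c$ by $\bar\chi=\chi^{-1}$. Thus $c\otimes\bar c$ is $H_1$-invariant.

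Assume $n\ge\nu(k,1,1)$. Apply Proposition 4.1 with $s=1$, $\mathcal C=\{c\}$, $d_0=c$ and $d_1=\bar c$. By (c), only one term survives in the shuffle expansion of the wedge product. So by (b),
$$\tilde\theta_{c\otimes\bar c}(w^0,w^1)(\xi^0,\xi^1)=\tilde\theta_c(w^0)(\xi^0)\cdot\tilde\theta_{\bar c}(w^1)(\xi^1)\ne0 .$$
Apply Lemma 5.1, with $\Pi$ spanned by $\xi^0$ and $\xi^1$. We get a visible $H_1$-invariant symbol of degree $2k$ on a pair $(Z',B)$, where $\dim Z'=2k$ and $\dim B=n-2k$. This contradicts the induction hypothesis if
$$n\ge\max\{\nu(k,1,1),\ \mu_D(2k,\ell-1)+2k\}.\tag{7}$$

**Case 2: $[H_1:H_0]\le D$.** In the finite-dimensional space of symbols of degree $k$, those that are not visible form a $G$-stable subspace. Choose a $G$-stable complement and replace $c$ by its projection to that complement. It remains visible and $H_0$-invariant. Now every nonzero linear combination of its translates is visible.

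Let $c_0=c,c_1,\dots,c_s$ be its distinct $H_1$-translates, so $s<D$. If $s=0$, the induction hypothesis applies directly. Otherwise assume $n\ge\nu(k,s,2D)$, and apply Proposition 4.1 with
$$\mathcal C=\{c_i,\bar c_i:0\le i\le s\},\qquad d_0=c_0,\qquad d_j=\bar c_0-\bar c_j\quad(j\ge1).$$
Put $f_i=\tilde\theta_{c_i}(w^0)(\xi^0)$ and $a_{ij}=\tilde\theta_{\bar c_i}(w^j)(\xi^j)$. By (b), $f_0\ne0$ and $a_{0j}\ne a_{jj}$ for $j\geq 1$. Therefore
$$\sum_{i=0}^sf_i\prod_{j=1}^s(a_{ij}-a_{jj})=f_0\prod_{j=1}^s(a_{0j}-a_{jj})\ne0 .$$
Expanding the left side, we find a subset $I\subset\{1,\dots,s\}$ such that
$$\sum_{i=0}^sf_i\prod_{j\in I}a_{ij}\ne0.\tag{8}$$

The symbol $c'=\sum_ic_i\otimes\bar c_i^{\,\otimes|I|}$ is $H_1$-invariant. By (c), the number (8) is the value of $\tilde\theta_{c'}\big(w^0,(w^j)_{j\in I}\big)$ on $\big(\xi^0,(\xi^j)_{j\in I}\big)$. Indeed, in a nonzero shuffle term the first factor must take the vectors $\xi^0$, the second must then take the next block, and so on.

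Lemma 5.1 gives a pair $(Z',B)$ with $\dim Z'=k(1+|I|)\le kD$ and $\dim B=n-2ks$. This contradicts the induction hypothesis if
$$n\ge2kD+\max_{k'\le kD}\mu_D(k',\ell-1).$$

Only finitely many lower bounds on $n$ were used, and they depend only on $k,\ell,D$. Their maximum defines $\mu_D(k,\ell)$.

When $D=1$, only Case 1 is needed. Iterate (7) through $k=1,2,\dots,m=2^{\ell-1}$. Since $\nu(k,1,1)$ is increasing and exceeds $2k$, we get
$$\mu_1(1,\ell)=\nu(m,1,1)+2m-2=m\binom{2m}m+m^2+4m-2 .$$
This is at most $2m\cdot4^m=2^{2^\ell+\ell}$, and it equals 22 for $\ell=2$. ∎

## 7. The sharp bound for one layer of radicals

We show that one can take $n(1,1)=3$. Suppose $Z$ is a curve, $G$ is abelian, and $Z/G=\mathbb P^1$. Suppose $Z$ maps nonconstantly to a generic $A$ of dimension $n\ge3$. As in Case 1, there is a visible symbol $c=\sum c_q[q]$ on which $G$ acts by a character. Put
$$\eta=\sum c_q\eta_q,\qquad\eta'=\sum\bar c_q\eta_q .$$

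The restrictions of $\eta$ and $\eta'$ to $T_Z$ are holomorphic $N$-valued 1-forms. Each, if nonzero, defines a Gauss map $Z\to\mathbb P(N)$, which extends across its zeros. Since $n\ge3$, a general $u\in N$ has $[u]$ outside the images of these maps. By (1), a general $u$ also satisfies
$$\gamma:=\sum\bar c_q\,q^*\gamma_u\ne0 .$$

Let $\mathcal T_u=p^{-1}(\mathbb C\,uu^t)$. This bundle has rank 2, and $\bigwedge^2\mathcal T_u^*\cong K_Z$ equivariantly. By (2), $\eta$ and $\eta'$ are holomorphic on $\mathcal T_u$ modulo $u$. So for $w,w'\in u^\perp$, the product $w\eta\wedge w'\eta'$ is an invariant holomorphic section of $K_Z$. It therefore vanishes.

Choose $w\in u^\perp$ with $w\eta|_{T_Z}\ne0$. There is a unique meromorphic section $\xi$ of $\mathcal T_u$ with $p(\xi)=uu^t$ and $w\eta(\xi)=0$. The vanishing of the products gives $w'\eta'(\xi)=0$ for all $w'\in u^\perp$. Hence $\eta'(\xi)=fu$, for a function $f$ that is $C^\infty$ away from the poles of $\xi$.

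Near any point, write $\xi=\xi_0+v$. Here $\xi_0$ is a holomorphic lift of $uu^t$ and $v$ is a meromorphic vector field on $Z$. The function $\eta'(v)$ is meromorphic, and it is holomorphic modulo $u$. If it had a pole, its leading coefficient would be proportional to $u$. That would put $[u]$ in the Gauss image of $\eta'$. So $\eta'(v)$ is holomorphic.

Thus $f$ is $C^\infty$ on all of $Z$, and (2) gives $\bar\partial f=\gamma$. A nonzero antiholomorphic 1-form on a compact curve is not $\bar\partial$-exact. This contradiction completes the proof of Theorem B. ∎

## 8. Curves and fields

We use two known facts.

* The Jacobian of a generic curve is simple [K].
* The ruled residue theorem [O]: if a valuation of $K(t)$ has residue field transcendental over the residue field $\kappa$ of $K$, then that residue field is a simple transcendental extension of a finite extension of $\kappa$.

**Lemma 8.1.** *Suppose an $(\ell,D)$-tower maps nonconstantly to the Jacobian of a generic curve $C$ of genus $g\geq 2$. Let $A$ be an abelian variety that receives a nonconstant map from a curve $C_0$ of genus at most $g$. Then an $(\ell,D)$-tower maps nonconstantly to $A$.*

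**Proof.** If $C_0$ has genus less than $g$, attach a smooth curve to it at one point to get a stable curve of compact type and genus $g$. Since $\overline{\mathcal M}_g$ is irreducible, this curve and $C$ are fibres of one family of stable curves over a smooth irreducible curve $T$.

The geometric generic fibre of this family specializes to $C$, so its moduli are generic over $\overline{\mathbb Q}$. Hence some field isomorphism $\mathbb C\cong\overline{\mathbb C(T)}$ carries $C$ to it. Its Jacobian is therefore simple, and receives a nonconstant map from a tower $X=X_\ell\to\dots\to X_0=\mathbb P^1$.

Choose a finite extension $K$ of $\mathbb C(T)$ over which all these maps and the deck transformations are defined. Let $R\subset K$ be a discrete valuation ring above the point of $T$ whose fibre contains $C_0$. Its residue field is $\mathbb C$. The relative Jacobian $\mathcal J$ is an abelian scheme over $R$, and its special fibre has a nonzero homomorphism $\rho:\mathcal J_0\to A$.

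Let $\mathcal D\subset\mathcal J$ be the closure of the image of $X$. The sum map from the $g$-fold fibre product of $\mathcal D$ over $R$ to $\mathcal J$ is surjective on the generic fibre, by simplicity. It is proper, hence surjective. So $\rho$ is nonconstant on some component $D_0$ of the special fibre of $\mathcal D$.

Normalize $\mathcal D$ in $K(X)$ and choose a prime divisor above $D_0$. It defines a discrete valuation of $K(X)$. Let
$$\kappa_0\subset\dots\subset\kappa_\ell$$
be the residue fields of its restrictions to the fields $K(X_i)$. They are function fields of complex curves, and $\kappa_\ell\supset\mathbb C(D_0)$. By the ruled residue theorem, $\kappa_0$ is rational.

The degree of $\kappa_i/\kappa_{i-1}$ is at most that of $X_i\to X_{i-1}$. If this cover is abelian, then so is $\kappa_i/\kappa_{i-1}$, since its Galois group is a quotient of the decomposition group. So the $\kappa_i$ define an $(\ell,D)$-tower, and it maps nonconstantly to $A$ through $D_0$. ∎

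**Proof of Theorem A.** Let $A$ be a generic principally polarized abelian variety of dimension $n=n(\ell,D)\ge3$. Intersect $n-1$ general members of the very ample system $|3\Theta|$. By adjunction, the resulting smooth curve has genus
$$1+\tfrac12(n-1)3^nn!\le n^{2n}.$$
By Lemma 8.1 and Theorem B, we can take $g(\ell,D)=n^{2n}$.

For $D=1$ we have $n\le2^{2^\ell+\ell}$, and so
$$\log_2\log_2(n^{2n})\le2^\ell+2\ell+2\le2^{\ell+2}.$$
This gives the stated bounds on $g(\ell,1)$ and on the radical depth.

For $\ell=D=1$, take instead a generic curve $C_0$ of genus 3. Its Jacobian is a generic abelian threefold. Lemma 8.1 and §7 give $g(1,1)=3$. ∎

**Proof of Corollary C.** (1) Let $Y\to C^m/G$ be nonconstant, with $Y$ of gonality at most $D$. Take a reduced irreducible component of $Y\times_{C^m/G}C^m$ that dominates $Y$, and normalize it. The result is Galois over $Y$, with group a subquotient of $G$. It is therefore an $(\ell+1,D)$-tower. One of its projections to $C$ is nonconstant, contrary to Theorem A.

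(2) Write $F$ as an extension of finite degree $D$ of $\mathbb C(t_1,\dots,t_r)$. Let $C$ be generic of genus at least $g(\ell+1,D)$. A nonconstant point of $C(F^{(\ell)})$ gives a tower of finite covers of $\mathbb P^r$, one of degree $D$ followed by $\ell$ abelian ones, whose top has a dominant rational map to $C$. Restricting over a general line gives an $(\ell+1,D)$-tower that dominates $C$. This is impossible, so $C(F^{(\ell)})=C(\mathbb C)$.

That $F^{(\ell)}$ is not ample now follows from a theorem of Fehm [F], or directly as follows. Choose an affine open set $C^\circ\subset C$, a regular function $f$ on it with a simple zero at a point $P$, and an element $t\in F\setminus\mathbb C$. The curve $f(x)=t\,f(y)$ in $C^\circ\times C^\circ$ is smooth at $(P,P)$. Any $F^{(\ell)}$-point of it has $x,y\in C(\mathbb C)$, and hence $f(x)=f(y)=0$. So it has only finitely many such points. ∎
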